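# The mean 2-torsion in class groups of cyclic cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean of $|\mathrm{Cl}(K)[2]|$ over cyclic cubic fields is $3/2$, as Malle predicted, and not the Cohen–Lenstra value $5/4$. Consequently at least $5/6$ of cyclic cubic fields have odd class number and units of every signature. More generally, we find the mean size of 2-Selmer groups with arbitrary local conditions at finitely many places, over cubic fields with any fixed quadratic resolvent other than $\mathbb Q(\sqrt{-3})$. The proof converts the count into periods of $SO_3$ in $G_2$ and applies a consequence of Ratner's theorem.

## 1. Introduction

For a squarefree integer $D$, let $\mathcal K_D$ be the set of cubic fields whose discriminant is $D$ times a square, ordered by absolute discriminant. Thus $\mathcal K_1$ is the family of cyclic cubic fields.

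### Previous work

Breen, Varma and Voight [BVV] predict that about 97% of cyclic cubic fields have units of every signature. Their prediction rests on Malle's conjecture [M] for the 2-rank of the class group, which gives $|\mathrm{Cl}(K)[2]|$ the mean $3/2$. Both possible signature ranks are known to occur infinitely often, in explicit families of density zero (Washington, and the appendix with Elkies; see [BVV]).

Few such means are known for torsion prime to the degree. They include 3-torsion for quadratic fields [DH] and for certain 2-extensions [LWW], and Bhargava's values $5/4$ and $3/2$ for 2-torsion over all real and all complex cubic fields [B]. Bhargava's theorem says nothing about $\mathcal K_D$, which has density zero. For $\mathcal K_D$ the best published estimate I know is the pointwise bound $|\mathrm{Cl}(K)[2]|\ll|\mathrm{disc}\,K|^{0.2785}$ of [BSTTTZ].

Counting $A_4$-quartic fields is a related problem. Loughran and Paterson [LP] proved the expected lower bound, and the problem is also the subject of a recent preprint [WX]. Its text was not available to me, so I cannot rule out overlap with the case $D=1$ below. An asymptotic count of all $A_4$-fields does not by itself give the mean, since the unramified extensions have density zero among them.

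### Results

**Theorem 1.** *The mean of $|\mathrm{Cl}(K)[2]|$ over $\mathcal K_D$ exists and has the following values.*

| $D=1$ | $D>1,\ D\ne3$ | $D=-1$ | $D<-1,\ D\ne-3$ |
|:-:|:-:|:-:|:-:|
| $3/2$ | $5/4$ | $2$ | $3/2$ |

*For $D=3$ it is $3/2$ over the fields totally ramified at $3$, and $5/4$ over the others. These values do not change if finitely many completions of $K$ are prescribed.*

**Corollary 2.** *The cyclic cubic fields with odd class number and units of every signature have lower density at least $5/6$. Those with a totally positive system of fundamental units have upper density at most $1/6$.*

For comparison, Malle's conjectured density of odd class numbers is $0.853$. We do not prove that this density or the one in [BVV] exists, and we do not treat $D=-3$.

Both results follow from a mass formula. For a cubic étale $k$-algebra $K$, put
$$\mathcal C(K)=\ker\big(\mathrm{Nm}:K^\times/K^{\times2}\to k^\times/k^{\times2}\big).$$
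When $k=\mathbb Q_v$, set $\chi(\delta)=1$ if the form $\mathrm{Tr}(\delta\xi^2)$ is isotropic, and $\chi(\delta)=-1$ otherwise.

**Theorem 3.** *Let $D\neq-3$, and let $S$ be a finite set of places containing $\infty$ and the primes dividing $6D$. For $v\in S$ fix a cubic étale $\mathbb Q_v$-algebra $K_v$ of discriminant $D$, with $r_v$ field factors, and an $\mathrm{Aut}(K_v)$-stable subset $\Sigma_v\subset\mathcal C(K_v)$. Let $K$ run over the fields of $\mathcal K_D$ with these completions. Then the mean number of nontrivial $\delta\in\mathcal C(K)$ that lie in $\Sigma_v$ for $v\in S$ and have even valuations outside $S$ is*
$$\prod_{v\in S}\frac{|\Sigma_v|}{2^{r_v-1}}+\prod_{v\in S}\frac{\sum_{\delta\in\Sigma_v}\chi(\delta)}{2^{r_v-1}}.$$

The second term comes from Hilbert reciprocity. Compare the heuristics in [R] and [LS].

*Proof of Theorem 1 and Corollary 2.* Quadratic characters of $\mathrm{Cl}(K)$ correspond to classes $\delta$ with $K(\sqrt\delta)/K$ unramified at every place. The norm of such a class is unramified over $\mathbb Q$, hence trivial. Take $\Sigma_\infty=\{1\}$, and let $\Sigma_p$ consist of the unramified classes in $\mathcal C(K_p)$. Some factor of $K_p$ has odd ramification index, so $|\Sigma_p|=2^{r_p-1}$. The first product is therefore $1/4$ for $D>0$ and $1/2$ for $D<0$.

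The sign $\chi$ is constant on $\Sigma_p$ if $K_p$ is a field, or if $p$ is odd and unramified. Suppose $K_p=\mathbb Q_p\times\mathbb Q_p[\sqrt D]$ with the second factor split or ramified. Up to automorphism the nontrivial class is $(1,\nu)$, where $\nu$ is the unramified nonsquare of $\mathbb Q_p$. Comparing $\langle1,2,2D\rangle$ with $\langle1,2\nu,2\nu D\rangle$ gives
$$\chi(1,\nu)/\chi(1)=(\nu,-D)_p=(-1)^{\mathrm{ord}_pD}.$$
So the second product vanishes if $K_p$ is not a field for some $p\mid D$. This is automatic for $p\ne3$, by tameness. In the remaining cases $D\in\{1,-1,3\}$ and $\chi$ is constant on each $\Sigma_v$, so the two products are equal by reciprocity. Adding the trivial class gives Theorem 1.

For cyclic $K$ the order $|\mathrm{Cl}(K)[2]|$ is a power of $4$, so even class numbers have upper density at most $(1/2)/3$. Odd class number implies units of every signature [AF, Theorem V]. ∎

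### Method

A class $\delta$ determines a lattice of rank three. We count classes together with a primitive pair of lattice vectors, which we call a frame. The main observation (Proposition 4) is that the space of frames is an open subset of $E^\times\times\mathcal F$. Here $E=\mathbb Q(\sqrt{-3D})$, and $\mathcal F$ is a homogeneous space for $G_2$. For each $z\in E^\times$, the number of frames is a sum of periods over translates of an $SO_3$-orbit, and these translates equidistribute.

Several ingredients are borrowed. Orbits of self-adjoint operators are used as in [BG], and small representatives of square classes as in [BSTTTZ]. Counting lattices through their vectors follows [ST]. The upper bounds use the methods of [BH] and [Sh]. The use of Ratner's theorem at a critical scale is in the spirit of [EM].

**Conventions.** The field $E$ has ring of integers $\mathcal O$, conjugation $x\mapsto\bar x$ and norm $N$. We write $E_k=E\otimes k$. Implied constants, and the positive constants $C$ and $c$, may depend on the fixed data but never on a prime $p\notin S$. Adelic measures are Tamagawa measures, and $[G]=G(\mathbb Q)\backslash G(\mathbb A)$.

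We may enlarge $S$ freely. Indeed, for $p\nmid 6D$ there are $2^{r_p-1}$ unit classes in $\mathcal C(K_p)$. They all have $\chi=1$, because the different is a square and so the form has a self-dual lattice.

## 2. Frames and octonions

### 2.1. The fields

For $\pi\in E_k^\times$, let $K_\pi\subset E_k[u]/(u^3-\pi/\bar\pi)$ consist of the elements
$$\alpha_t=t_0+t_1u+\bar t_1u^{-1},\qquad t=(t_0,t_1)\in k\times E_k .$$
This is a cubic étale $k$-algebra of discriminant $D$. The characteristic polynomial of $\alpha_t$ is
$$x^3-3t_0x^2+3\Delta_1(t)x-F_t(\pi)/N\pi,\tag{1}$$
where
$$\Delta_1=t_0^2-Nt_1,\qquad F_t(\pi)=(t_0^3-3t_0Nt_1)N\pi+\mathrm{Tr}(t_1^3\pi^2).$$

The torus $E^\times/\mathbb Q^\times$ has $H^1$ killed by $2$, and its 3-torsion is $\mathbb Z/3$ twisted by $\mathbb Q(\sqrt D)$. By Kummer theory, every cubic étale algebra of discriminant $D$ is some $K_\pi$. The fields in $\mathcal K_D$ correspond to pairs of mutually inverse nontrivial classes in $E^\times/\mathbb Q^\times E^{\times3}$.

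Fix representatives $\mathfrak c$ of the ideal classes of $E$, supported above $S$. Each class in $E^\times/\mathbb Q^\times E^{\times3}$ contains a $\pi$ with $(\pi)=\mathfrak a\mathfrak c^3$, where $\mathfrak a$ is integral and $N\mathfrak a$ is a squarefree product of split primes. The class determines $\mathfrak a$. Modulo cubes of units, the pairs $(\mathfrak c,\pi)$ in a class form a torsor under the finite group of such pairs in the trivial class. So all fields occur equally often. Once $K_3$ is fixed, $|\mathrm{disc}\,K_\pi|$ is a constant times $(N\mathfrak a)^2$.

Call a set of elements $\pi\in E^\times$ a *reduced family* if:

- each $K_\pi$ is a field, and $\|\pi\|^2\ll|N\pi|$ at infinity;
- $\pi$ stays in a compact subset of $E_p^\times$ for $p\in S$;
- $\pi\in\mathcal O_p$ and $\mathrm{ord}_pN\pi\le1$ for $p\notin S$.

The representatives above, taken in a fundamental sector for the cubes of units, form a reduced family. Write $\mathrm{Sel}(\pi)$ for the group of classes in $\mathcal C(K_\pi)$ with even valuations outside $S$.

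### 2.2. Orbits

Let $I$ be a ternary quadratic space over $\mathbb Q$ of determinant $1$, and let $H=SO(I)$. Extend its dot and cross products $E$-bilinearly. Let $\mathcal W$ be the $\mathbb Q$-variety of pairs $(\pi,U)$, where $U$ is a self-adjoint operator on $I\otimes E$ with $U\bar U=1$ and characteristic polynomial $x^3-\pi/\bar\pi$. We assume $\mathcal W(\mathbb R)\ne\emptyset$.

Letting $u$ act by $U$ makes $I_k$ a free $K_\pi$-module of rank one. Its form is then $D\,\mathrm{Tr}(\delta\xi^2)$ with $\delta\in\mathcal C(K_\pi)$. Thus the $H(k)$-orbits over $\pi$ correspond to the classes $\delta$ for which this form is isometric to $I_k$. The stabilizer is $\{\xi\in K_\pi:\xi^2=1,\ \mathrm{Nm}\,\xi=1\}$.

Give $\mathcal W$ the volume form $d\pi\,dh$, and write $O_{\pi,\delta}(\varphi)=\int_{H(\mathbb Q_v)}\varphi(h(\pi,U))\,dh$. Then
$$\int_{\mathcal W(\mathbb Q_v)}\varphi=\int_{E_v^\times}\sum_\delta2^{1-r_v}O_{\pi,\delta}(\varphi)\,d\pi .\tag{2}$$

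Put $\tau=\pi U^{-1}$ and
$$\mathcal L_U=\{x\in I\otimes E_k:x=U\bar x\}=\tau I_k.$$
Since $\det\tau=\pi N\pi$, the form $\det/\pi$ is a $k$-valued volume form on $\mathcal L_U$. For $x=\tau\xi$, taking traces against $1$ and $u^{-1}$ shows that
$$t=3D(x\cdot\bar x,\ \bar x\cdot\bar x)\quad\text{gives}\quad\alpha_t=N\pi\,\delta\,(3D\xi)^2.\tag{3}$$

### 2.3. Frames

Let $\mathcal Z$ be the variety of *frames* $\mathbf x=(\pi,U,x_1,x_2)$, with $x_1,x_2\in\mathcal L_U$ independent. It is smooth and geometrically irreducible of dimension $11$, with volume form $d\mathbf x=d\pi\,dh\,dx_1\,dx_2$.

A frame extends to a basis $V=(x_1,x_2,x_3)$ of $\mathcal L_U$ with $\det V=\pi$. Conversely, suppose $V$ is invertible, every $x_i\cdot\bar x_j$ lies in $k$, and $\mathrm{tr}(V^{-1}\bar V)=0$. Then $\pi=\det V$ and $U=V\bar V^{-1}$ define a frame. Set
$$n=x_1\times x_2,\quad e=-(x_1\times\bar x_2+\bar x_1\times x_2),\quad\eta=n\cdot\bar n,\quad z=\frac{n\cdot n}{\pi}.$$
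The trace condition reads $n\cdot\bar x_3=e\cdot x_3$.

If $x_i=\tau\xi_i$, a computation in an eigenbasis of $U$ gives $e=N\pi\,\xi_1\times\xi_2$. It also gives
$$n=Ue,\qquad\bar n=U^{-1}e,\qquad\eta=e\cdot e,\qquad e\cdot\bar n=\bar\pi z.\tag{4}$$

There are two scalings of frames. An element $\lambda\in E^\times$ sends $\mathbf x$ to $(\lambda^3\pi,(\lambda/\bar\lambda)U,\lambda x_1,\lambda x_2)$ and multiplies $z$ by $\lambda$. A scalar $r$ sends $\mathbf x$ to $(r\pi,U,x_1,x_2)$ and divides $z$ by $r$. Let $\mathcal Z^\circ=\{Nz\ne0\}$.

### 2.4. The group $G_2$

Realize the split octonions as Zorn vector matrices over $I$. A trace-zero element is a triple $(s,a,b)$, with $s$ a scalar and $a,b\in I$. A *null pair* is an independent pair $w=(w_1,w_2)$ of trace-zero elements with all products $w_iw_j=0$. Explicitly,
$$a_i\cdot b_j=-s_is_j,\qquad a_1\times a_2=s_1b_2-s_2b_1,\qquad b_1\times b_2=s_1a_2-s_2a_1.\tag{5}$$

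Let $\omega$ be a primitive cube root of unity. The automorphisms
$$\rho(s,a,b)=(s,\omega a,\omega^2b),\qquad\iota(s,a,b)=(-s,-b,-a)$$
generate a group $S_3$ commuting with $H$. Put $y^+=\omega a-\omega^2b$ and $y^-=\omega^2a-\omega b$. Then $\iota$ exchanges $y^+$ and $y^-$. Up to an identification with $I$, the maps $y^\pm$ are the projections to the fixed spaces of the other two involutions $\iota^\pm$.

Twist the algebra by $\iota$ and the character of $\mathbb Q(\sqrt D)$. The trace-zero part becomes $\mathbb Q\sqrt D\oplus(I\otimes E)$, with $y=(y^+,y^-)$ the second projection. Let $G\supset H$ be the automorphism group of the twisted algebra, and let $\mathcal F$ be its variety of null pairs.

We use the following standard facts about $G_2$. The variety $\mathcal F$ is homogeneous of dimension $9$. The stabilizer of a null pair is the unipotent radical of a parabolic subgroup, whose Levi factor is $GL_2$ of the plane spanned by the pair. The scalar $r$ in this $GL_2$ has weights $1,1,0,0,0,-1,-1$ on the trace-zero octonions, and determinant $r^6$ on the Lie algebra of the radical. So the invariant volume form $dw$ is homogeneous of degree $6$.

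For $w\in\mathcal F$, form $n,e,\eta$ from the vectors $y(w_1),y(w_2)$, and put $\varpi(w)=n\cdot n$.

**Proposition 4.** *There is an $H$-equivariant open immersion $\mathcal Z^\circ\to E^\times\times\mathcal F$, $\mathbf x\mapsto(z,w)$, defined over $\mathbb Q$, such that*
$$x_i=z\,y(w_i),\qquad\pi=z^3\varpi(w).$$
*After rescaling $dw$ by a rational constant, $d\mathbf x=(Nz)^2\,dz\,dw$.*

*Proof.* We first show that $e\cdot n=n\cdot n$ on $\mathcal F$. Put $A=a_1\times a_2$, $B=b_1\times b_2$ and $M=a_1\times b_2+b_1\times a_2$. Then
$$n=\omega^2A+\omega B-M,\qquad n-e=(2+\omega^2)A+(2+\omega)B.$$
Using $SL_2$, assume $s_1=0$. By (5), $A=-s_2b_1$ and $B=-s_2a_1$. It follows that $A\cdot B=0$, $A\cdot M=-B\cdot B$ and $B\cdot M=-A\cdot A$. Hence $n\cdot B=\omega\,n\cdot A$, and so $n\cdot(n-e)=0$.

The open set $\{\eta N\varpi\ne0\}\subset\mathcal F$ contains the pair $(0,a,0),(0,0,b)$ with $a,b$ orthonormal, so it is nonempty. On this set, the identity just proved shows that
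$$V=\big(y(w_1),\ y(w_2),\ \varpi\bar n/\eta\big)$$
defines a frame with $z=1$.

The resulting map to $\{z=1,\ \eta\ne0\}$ is finite, because $s_i^2=-a_i\cdot b_i$. It is also injective. Indeed $(s_1,s_2)$ is determined up to sign, and if both signs satisfied (5) with $s_1=0\ne s_2$, then $w_1=0$. Both varieties are smooth and irreducible of dimension $9$, so the map is an isomorphism.

Its inverse extends to $\{z=1\}$ by normality, since the $s_i^2$ are regular there. Using the $E^\times$-scaling, we obtain a birational morphism on $\mathcal Z^\circ$.

Let $J$ be the ratio of $(Nz)^2dz\,dw$ to $d\mathbf x$. It is regular, and nonzero where $\eta\ne0$. Where $\bar n,e,n$ are independent, (4) and $U^3=\pi/\bar\pi$ recover $U$. The morphism is injective on that open set, hence an open immersion there, and again $J\ne0$.

In eigencoordinates the remaining locus is $e_1^2+e_2^2+e_3^2=e_1e_2e_3=0$, which has codimension two. So $J$ is a unit. The morphism is then étale and birational, hence an open immersion.

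The divisors $z=0$ and $\bar z=0$ are geometrically irreducible, and the units on $\mathcal Z$ are monomials in $\pi,\bar\pi$. Thus $J$ is a constant times $(Nz)^i(N\pi)^j$. Both volume forms have degree $6$ under the first scaling with $\lambda$ rational, so $i+3j=0$. Both are invariant under the second, which sends $(z,w)$ to $(z/r,rw)$, so $i=j$. Hence $J$ is constant. ∎

In particular $\mathcal F(\mathbb R)\neq\emptyset$. The twisted octonion algebra is therefore split over $\mathbb R$, and so over $\mathbb Q$.

## 3. Upper bounds from conics

Say that $t\in\mathbb Z\times\mathcal O$ *represents* $(\pi,\delta)$ if $\alpha_t\in N\pi\cdot\delta\cdot K_\pi^{\times2}$. In that case $F_t(\pi)$ is a nonzero square. Moreover $\delta$ is the class of $\alpha_t\mathrm{Nm}\,\alpha_t$, so it is determined by $\pi$ and the line through $t$.

**Proposition 5.** *Let $\pi$ run over the members of a reduced family with $|N\pi|\le X$.*

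*(a) For $Y\ll X^{1/3}$, the number of pairs $(\pi,\delta)$ with $1\ne\delta\in\mathrm{Sel}(\pi)$ that are represented by some $t$ with $\|t\|\le Y$ is $O(X^{1/2}Y^{3/2}+X^{6/7})$.*

*(b) $\sum_\pi|\mathrm{Sel}(\pi)|\ll X$.*

*(c) For $P\ge1$, $\ \sum_\pi|\mathrm{Sel}(\pi)|\cdot\#\{p\mid N\pi:P<p\le2P\}\ll XP^{3/4}$.*

Put $\Delta_2=t_0^2-4Nt_1$, $Q=\Delta_1\Delta_2$ and $\Delta=\Delta_1^2\Delta_2$. The binary form $F_t$ has discriminant $\mathrm{disc}(E)\,\Delta(t)$. Write $\mathbb P$ and $\mathbb E$ for probability and mean over $t\in\mathbb Z_p\times\mathcal O_p$. The $\Delta_i$ define distinct smooth conics and $Q(1,0)=1$, so
$$1>\mathbb P(p\mid Q)=2/p+O(p^{-2}),\qquad\mathbb P(p^k\mid Q)\ll\min(p^{-2},p^{-k/2})\quad(k\ge2).$$

**Lemma 6.** *Fix $A$ and $0\le\sigma<1/2$, and let $f=\prod_pf_p$. With $k=\mathrm{ord}_pQ(t)$, suppose that $f_p(t)$ depends only on $t\bmod p^{k+1}$, lies in $[0,(k+1)^A]$, and equals $1$ if $k=0$. Then*
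$$\sum_{Y\le\|t\|<2Y,\ Q(t)\ne0}f(t)|\Delta(t)|^{-\sigma}\ll Y^{3-6\sigma}\prod_{p\le Y}\mathbb Ef_p.$$

*Proof.* We have $f\ll Y^\epsilon$ and $\prod\mathbb Ef_p\gg(\log Y)^{-2}$, so contributions with a power saving may be discarded.

For dyadic $A_1\le A_2$, the number of $t$ with $|\Delta_1|,|\Delta_2|$ of sizes $A_1,A_2$ in some order is $O(Y^\epsilon A_1A_2^{1/2})$. To see this, choose $t_0\ll A_2^{1/2}$ and then $Nt_1$. Thus the $t$ with $\min|\Delta_i|\le Y^{7/4}$ contribute $O(Y^{(11/4)(1-2\sigma)+\epsilon})$, which is negligible.

Cover the other $t$ by cubes $\mathcal B$ of side $Y^{1/2}$. On each cube $|\Delta|$ varies by a bounded factor. The two conics are at worst simply tangent, so $|\Delta|^{-\sigma}$ is locally integrable. It therefore suffices to prove $\sum_{\mathcal B}f\ll|\mathcal B|\prod_{p\le Y}\mathbb Ef_p$.

Let $Z=Y^{1/100}$. Arrange the prime powers exactly dividing $Q(t)$ by increasing prime. Let $d$ be the longest initial product that is at most $Z$, and let $q$ be the next prime (or $\infty$). We discard two sets of $t$.

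- Suppose $q<Z^{1/2}$ and $d\le Z^{1/2}$. Then a proper prime power in $(Z^{1/2},Z]$ divides $Q(t)$. Such $t$ have density $\ll\sum_q\min(q^{-2},Z^{-1/4})\ll Z^{-1/8}$.
- Suppose $q\le(\log Y)^2$ and $d>Z^{1/2}$. Rankin's trick with exponent $1/4$ bounds the density by $Z^{-1/8+o(1)}$.

For the rest, let $j=1$ if $q\ge Z^{1/2}$, and otherwise define $j$ by $Z^{1/(j+1)}\le q<Z^{1/j}$. The primes not dividing $d$ contribute at most $C^j$ to $f$. Fix $d$, split into classes modulo $d^2$, and apply an upper bound sieve with the primes below $Z^{1/(j+1)}$ not dividing $d$. This gives
$$\ll|\mathcal B|\,C^jj^2(\log Y)^{-2}\gamma(d),$$
where $\gamma$ is multiplicative with $\gamma(p^k)=\mathbb E(f_p1_{\mathrm{ord}_pQ=k})/\mathbb P(p\nmid Q)$.

For $j\geq2$, the integer $d$ exceeds $Z^{1/2}$ and is $Z^{1/j}$-smooth. For any fixed $C'$, Rankin's trick with exponent $2C'j/\log Z=o(1)$ saves a factor $e^{-C'j}$ in the sum over $d$. Finally,
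$$\prod_{p\le Y}\sum_k\gamma(p^k)\asymp(\log Y)^2\prod_{p\le Y}\mathbb Ef_p.$$
Summing over $j$ proves the lemma. ∎

*Proof of Proposition 5.* Multiplying by a fixed integer, we may assume $\pi\in\mathcal O$.

**Degenerate $t$.** If $\Delta_2=0$, then (1) gives $\alpha_t(\alpha_t-3t_0/2)^2=\mathrm{Nm}\,\alpha_t$, so $\delta=1$.

If $\Delta_1=0$, then by Hilbert 90, $t$ is proportional to $(N\lambda,\lambda^2)$ with $\lambda\in\mathcal O$ primitive and $\|\lambda\|\ll X^{1/6}$. For that vector $F_t(\pi)=\mathrm{disc}(E)\,l^2$, where
$$l=(\lambda^3\pi-\bar\lambda^3\bar\pi)/\sqrt{\mathrm{disc}(E)}\in\mathbb Z.$$
A prime $p\notin S$ dividing $l$ but not $N\lambda$ cannot divide $N\pi$. By (1), the roots then have valuations $0,\mathrm{ord}_pl,\mathrm{ord}_pl$, so $\mathrm{ord}_pl$ is even.

There are therefore $O(X^{1/4+\epsilon}\|\lambda\|^{3/2})$ values of $l$, each arising from $O(X^{1/2}\|\lambda\|^{-3})$ values of $\pi$. The sum over $\lambda$ is $O(X^{5/6+\epsilon})$.

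**Lattices.** Write each remaining representative as $gt$ with $t$ primitive. We may take $g\ge1$ squarefree. Then
$$F_t(\pi)=gy^2,\qquad y\in\mathbb Z.\tag{6}$$
This is a nonsingular conic, and each of its projective points accounts for $O(1)$ values of $\pi$.

Let $p\notin S$ and $k=\mathrm{ord}_p\Delta$. The form $F_t$ is primitive at $p$, so it is equivalent to $aX_1^2+p^kbX_2^2$ with $a,b$ units. Solutions satisfy $aX_1^2\equiv gy^2\pmod{p^k}$. They therefore lie in $k+1$ lattices of index at least $p^k$, and in a single one if $ag$ is not a square in $\mathbb Q_p$. For $p\in S$ the bound $k+1$ and the index $p^k$ hold up to constants.

Suppose that $p\notin S$, $p\nmid g$ and $\mathrm{ord}_pQ=1$. We claim that $p\nmid y$.

- If $p\mid\Delta_2$, then $k=1$, and $p\mid y$ would force $p\mid\pi$.
- If $p\mid\Delta_1$, then $t_0$ and $Nt_1$ are units. So $p\mid y$ forces $p\nmid N\pi$. The Newton polygon of (1) then gives a root of valuation $1$, contradicting $\delta\in\mathrm{Sel}(\pi)$.

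So we may take the number of lattices at $p$ to be $\nu_p(t)=1+\big(\frac{ag}p\big)$ when $p\notin S$ and $\mathrm{ord}_pQ=1$, and $\nu_p(t)=k+1$ otherwise. Since $F_t$ is cubic in $t$, scaling $t$ by a nonresidue reverses the symbol. Hence $\mathbb E\nu_p=1+O(p^{-2})$. Put $\nu=\prod\nu_p$.

The points $(\pi,y)$ lie in a box of volume $\asymp X^{3/2}\|t\|^{3/2}$. Set
$$\mathcal R=X^{3/2}\|t\|^{3/2}/|\Delta(t)|\gg1.$$
Each lattice contributes $O(\mathcal R^{1/3})$ projective points. To see this, rescale the box to a cube and project the points to its faces, where they lie on $O(1)$ convex arcs. Among $m\ge3$ points on such an arc, three span a triangle of area $O(m^{-3})$. The determinant of the three lattice vectors is nonzero, so $\mathcal R^{-1}\ll m^{-3}$.

**Proof of (a).** By Lemma 6, the vectors with $\|t\|\asymp Y'$ contribute $O(X^{1/2}Y'^{3/2})$, uniformly in $g$. Sum over dyadic $Y'\le Y/g$, and then over $g$.

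**Proof of (b).** Let $\mathfrak f$ be the product of the ramified primes of $K_\pi$ outside $S$. Away from $S$, the $\alpha_t$ with $t$ integral form the ideal $\mathfrak f^{-1}$. Write $(\delta)=\mathfrak b^2\mathfrak s$, with $\mathfrak s$ squarefree and supported above $S$.

Minkowski's theorem gives $0\ne\xi\in\mathfrak f^{-2}\mathfrak b^{-1}$ such that all conjugates of $N\pi\,\delta\xi^2$ are $O(|N\pi|^{1/3})$. After multiplying by a fixed square, we get a representative with $\|t\|\ll X^{1/3}$. Now apply (a).

**Proof of (c).** By (b), we may assume that $P$ is large and $P\le(\log X)^2$. Put $W=\exp(P^{1/4})$. Trivial classes, degenerate $t$, and primitive $t$ with $\|t\|\le W$ contribute $O(X)$ in total.

For the other $t$, let $d$ be the $W$-smooth part of $\Delta(t)$, and impose the lattice conditions only at primes exceeding $W$. Suppose one such lattice contains $m$ of our projective points. For a prime ideal $\mathfrak p$ of norm $p\in(P,2P]$, let $m_{\mathfrak p}$ of them satisfy $\mathfrak p\mid\pi$.

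The determinant of three points, divided by the index of the lattice, is a nonzero integer of size $O(\mathcal Rd)$. It is divisible by $p$ if all three satisfy $\mathfrak p\mid\pi$. Hence $\sum_{\mathfrak p}\binom{m_{\mathfrak p}}3\ll m^3\log(C\mathcal Rd)$, and Hölder's inequality gives
$$\sum_{\mathfrak p}m_{\mathfrak p}\ll P+P^{2/3}m\,(\log C\mathcal Rd)^{1/3}.$$

Summing over the lattices bounds the contribution of $(g,t)$ by a constant times
$$P\nu'(t)+P^{2/3}(\log W)^{1/3}\,\mathcal R^{2/5}\,\nu(t)\prod_{p\le W}\Big(1+\frac{\mathrm{ord}_p\Delta\cdot\log p}{\log W}\Big).$$
Here $\nu'$ is $\nu$ with $\nu_p$ replaced by $\min(1,\nu_p)$ for $p\le W$. For $p\nmid g$ this new factor has mean $1-1/p+O(p^{-2})$.

Apply Lemma 6 to both terms. The range $\|t\|\asymp Y'$ contributes
$$\ll P^{3/4}\big(g^\epsilon Y'^3+X^{3/5}Y'^{6/5}\big).$$
Summing over dyadic $Y'\ll X^{1/3}/g$ and over $g$ proves (c). ∎

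## 4. Integral structures

Enlarge $S$ so that every $p\notin S$ is sufficiently large, and all our varieties and volume forms have good reduction there. Let $I_p$ be the unimodular lattice in $I\otimes\mathbb Q_p$, and put $\Lambda_U=\mathcal L_U\cap(I_p\otimes\mathcal O)$. A pair of vectors is *primitive* in a lattice if it extends to a basis. Define
$$\mathcal W_p=\{(\pi,U):\mathrm{ord}_pN\pi\le1,\ \Lambda_U\text{ has volume }1\},$$
$$\mathcal M_p=\{\mathbf x:(\pi,U)\in\mathcal W_p,\ (x_1,x_2)\text{ is primitive in }\Lambda_U\}.$$
These sets are compact and open, and $\pi$ is integral on them.

**Lemma 7.** *(a) Let $\pi\in\mathcal O_p$ with $\mathrm{ord}_pN\pi\le1$. Then $O_{\pi,\delta}(1_{\mathcal W_p})$ equals $\mathrm{vol}\,H(\mathbb Z_p)$ if $\delta$ is a unit class, and is zero otherwise. Consequently $\mathrm{vol}\,\mathcal M_p=1+O(p^{-2})$.*

*(b) For any $(\pi,U)$ such that $\Lambda_U$ has volume $1$, the function $z$ is an $\mathcal O_p$-valued quadratic form in $x_1\wedge x_2\in\wedge^2\Lambda_U$.*

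*Proof.* (a) If $V$ is integral with determinant $\pi$, then $\tau=\bar V\,\mathrm{adj}V$ is integral. The elements $\tau,\bar\tau$ generate the maximal order of $K_\pi\otimes E$, so $I_p$ is a self-dual fractional ideal. Such an ideal exists exactly when $\delta$ is a unit class, and it is then unique.

Conversely, for this ideal $\Lambda_U=\tau\mathfrak f^{-1}I_p$, where $\mathfrak f^3=(N\pi)$, and this lattice has volume $1$. The volume estimate follows from (2).

(b) Let $x_1,x_2,x_3$ be a basis of $\Lambda_U$ of determinant $\pi$. If $x\cdot\bar x_i=\bar x\cdot x_i$ for $i=1,2$, then
$$n\cdot\bar x-e\cdot x=z\,(x_3\cdot\bar x-\bar x_3\cdot x).$$
Indeed, both sides vanish at $x_1$ and $x_2$, and they agree on $E_p\bar n$ by (4). These vectors span all such $x$ when $\eta\ne0$, and the general case follows by continuity.

The alternating form $(x'\cdot\bar x-\bar x'\cdot x)/\sqrt{-3D}$ is unimodular on $I_p\otimes\mathcal O$. So we can choose $x$ integral with the last factor a unit. ∎

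### 4.1. Cells

Let $L=\mathbb Z_p\sqrt D\oplus(I_p\otimes\mathcal O)$ be the lattice of integral trace-zero octonions. A *cell* is the set of primitive null pairs in a lattice $\gamma L$, with $\gamma\in G(\mathbb Q_p)$. The group $G(\mathbb Z_p)$ is transitive on the cell of $L$. Every cell has volume $(1-p^{-2})(1-p^{-6})$.

We need two facts about small values.

**(P1)** If a polynomial of bounded degree has supremum at least $1$ on a cell, then it has valuation at least $k$ on a proportion $O(p^{-ck})$ of the cell. To prove this, pull back to the Weyl translates of the open Bruhat cell, and use Lagrange interpolation one variable at a time.

**(P2)** The locus $\varpi^+=\varpi^-=0$ has codimension at least two in $\mathcal F$. Indeed, $\varpi^\pm$ is invariant under the connected centralizer $SO_4$ of $\iota^\pm$. These two maximal subgroups generate $G$, so a common component of the two divisors would be $G$-stable, which is impossible.

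Now let $z\in\mathcal O_p\setminus p\mathcal O_p$, $j=\mathrm{ord}_pNz$ and $x_i=zy(w_i)$. An isotropic vector lies in $L$ as soon as its $y$-coordinate is integral. So for $j=0$, the pair $(x_1,x_2)$ is primitive in $I_p\otimes\mathcal O$ exactly when $w$ is primitive in $L$.

Suppose $j\ge1$. Then $p$ splits in $E$; say $z^+$ is a unit and $\mathrm{ord}_pz^-=j$. The involution $\iota^+$ is defined over $\mathbb Z_p$. It presents the integral octonions as the Cayley–Dickson double of $B=M_2(\mathbb Z_p)$:
$$(b+c\ell)(b'+c'\ell)=(bb'+c'^*c)+(c'b+cb'^*)\ell,$$
where $*$ is the adjugate. Thus $L=B^0\oplus B\ell$, with $B^0$ the trace-zero part. The pair $(x_1,x_2)$ is primitive exactly when $w$ is primitive in
$$L^*=B^0\oplus p^{-j}B\ell.$$

The group $SL_2$ acts by the automorphisms $c\mapsto\gamma c$, which preserve $\varpi^+$. Let $\mathcal G_j$ be the set of lattices $\Gamma\subset\mathbb Q_p^2$ with elementary divisors $(p^{-j},p^j)$. It has $p^{2j}(1+1/p)$ elements. Each gives an $SL_2$-translate of $L$,
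$$L_\Gamma=B^0\oplus\mathrm{Hom}(\mathbb Z_p^2,\Gamma)\,\ell\ \subset L^*.$$

**(P3)** Let $w_i=b_i+c_i\ell$ be a null pair in $L^*$, with $c_1,c_2$ not both in $p^{1-j}B$. Then $w$ lies in $L_\Gamma$ for exactly one $\Gamma\in\mathcal G_j$.

To see this, note that $c_k^*c_i=-b_ib_k$ is integral. So any two of the four columns have integral determinant. A column $c$ with $p^jc$ primitive then forces $\Gamma=\{c'\in p^{-j}\mathbb Z_p^2:\det(c,c')\in\mathbb Z_p\}$, and this lattice contains all four columns.

If instead $c_1,c_2\in p^{1-j}B$, then $x_1^-\equiv x_2^-\equiv0\pmod p$. This cannot happen on $\mathcal M_p$, since it would give $p^2\mid N\pi$.

**Lemma 8.** *For $z\in\mathcal O_p\cap E_p^\times$, the set $\{w:(z,w)\in\mathcal M_p\}$ is covered by $\beta_p(z)|Nz|_p^{-2}$ cells. Here $\beta_p$ depends only on the ideal $z\mathcal O_p$, equals $1$ on units, and equals $1+1/p$ when $\mathrm{ord}_pNz=1$. Moreover*
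$$\sum_{N\mathfrak d\ge p^2}\beta_p(\mathfrak d)/N\mathfrak d\ll p^{-2}.$$

*Proof.* Write $z=p^kz_0$ with $z_0\notin p\mathcal O_p$, and let $j=\mathrm{ord}_pNz_0$. Then $w'=p^kw$ satisfies $x_i=z_0y(w_i')$. So $w'$ is primitive in $L$ if $j=0$, and in some $L_\Gamma$ if $j\ge1$. This settles $k=0$, with $\beta_p\le1+1/p$.

Let $k\geq1$. We have $z_0^3\varpi(w')=p^k\pi$. Thus $p^k\mid\varpi(w')$ if $j=0$, and $p^k\mid\varpi^+(w')$ if $j\ge1$. By (P1), (P2) and point counting modulo $p$, this holds on a proportion $\vartheta$ of the cell, where
$$\vartheta\ll\min(p^{-2},p^{-ck})\quad(j=0),\qquad\vartheta\ll\min(p^{-1},p^{-ck})\quad(j\ge1).$$

Translate the cell back to $L$ and fix a pair $w^0$ in it. Let $a$ be the scalar $p^{-k}$ in the corresponding Levi subgroup. For $\kappa\in G(\mathbb Z_p)$, the pair $p^{-k}\kappa w^0$ is primitive in $\kappa aL$.

There are $O(p^{6k})$ lattices $\kappa aL$. Each determines the plane of $\kappa w^0$ modulo $p^k$, as the image of $p^k\kappa aL$ in $L/p^kL$. By transitivity, only a proportion $\vartheta$ of these lattices is needed. Hence $\beta_p(z)\ll p^{2k}\vartheta$. Since $N(z\mathcal O_p)=p^{2k+j}$, summing over $j$ and $k$ proves the bound. ∎

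### 4.2. The excess

For $z\in\mathcal O_p$ with $\mathrm{ord}_pNz\le1$, let $\Psi_p(z,\cdot)$ be the sum of the indicator functions of the cells in Lemma 8. Put $\Psi_p=0$ for other $z$. We next bound the extra frames that $\Psi_p$ counts. Write $m=\mathrm{ord}_pN\pi$.

**Lemma 9.** *On $\mathcal Z^\circ(\mathbb Q_p)$, the function $\Psi_p$ is supported on $\pi\in\mathcal O_p$, and $\Psi_p\le1_{\mathcal M_p}$ where $m\le1$.*

*Over each $(\pi,U)$ with $m\ge2$ there is a list of $\theta_p(\pi,U)$ lattices of volume $1$ in $\mathcal L_U$, with repetitions allowed, such that $\Psi_p(\mathbf x)$ is at most the number of them in which $(x_1,x_2)$ is primitive. The lists can be chosen so that*
$$O_{\pi,\delta}(\theta_p)\ll p^{m-2}\min(1,p^{C-cm}).$$

*Proof.* Let $\mathcal A$ be the set of frames with $z\in\mathcal O_p$, $\mathrm{ord}_pNz\le1$ and $(x_1,x_2)$ primitive in $\Lambda_U$.

**Step 1: lattices for $\mathcal A$.** Let $\mathbf x\in\mathcal A$. Choose $r\in\mathbb Q_p^\times$ so that $\Lambda_U$ has volume $1$ for $\pi/r$. By Lemma 7(b), $rz$ is integral, so $r\in\mathbb Z_p$. Thus $\pi\in r\mathcal O_p$ is integral, and $\mathbf x\in\mathcal M_p$ if $m\le1$. The lattice
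$$\Lambda(\mathbf x)=\mathbb Z_px_1+\mathbb Z_px_2+r\Lambda_U$$
has volume $1$ and contains $(x_1,x_2)$ primitively.

We have $\wedge^2\Lambda(\mathbf x)\subset\mathbb Z_p\,x_1\wedge x_2+r\wedge^2\Lambda_U$. So by Lemma 7(b), $z$ is integral on all pairs in $\Lambda(\mathbf x)$. On these pairs $Nz$ is a polynomial not divisible by $p^2$, and primitivity in $\Lambda_U$ is a nonempty open condition modulo $p$. Hence a proportion $1-O(1/p)$ of the pairs give frames $\mathbf x'\in\mathcal A$, and each has $\Lambda(\mathbf x')=\Lambda(\mathbf x)$.

The number $\theta^0(\pi,U)$ of lattices $\Lambda(\mathbf x)$ is therefore at most twice the volume of the fibre of $\mathcal A$ over $(\pi,U)$.

**Step 2: their number.** By (P3), $\mathcal A$ is covered by the cells defining $\Psi_p$ together with the cell of $L$. So Proposition 4 gives $\mathrm{vol}\,\mathcal A\le1+O(p^{-2})$. Lemmas 7 and 8 give $\mathrm{vol}(\mathcal A\cap\mathcal M_p)\ge1-O(p^{-2})$. Thus the part of $\mathcal A$ with $m\ge2$ has volume $O(p^{-2})$.

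Since $L_\Gamma\supset pL$, the supremum of $|N\varpi|_p$ on each of these cells is at least $p^{-8}$. By (P1), the part of $\mathcal A$ with a given $m$ has volume $O(p^{C-cm})$.

The function $\sum_\delta O_{\pi,\delta}(\theta^0)$ is constant on $\pi\mathcal O_p^{\times3}$, a set of measure $\gg p^{-m}$. So (2) gives
$$O_{\pi,\delta}(\theta^0)\ll p^m\min(1,p^{C-cm}),\tag{7}$$
with a further factor $p^{-2}$ when $m\ge2$ (after enlarging $C$).

**Step 3: where $\Psi_p$ exceeds $1_{\mathcal A}$.** We claim this happens only when $j=1$ and $w$ lies in $L$. Otherwise $\Gamma$ is unique by (P3), and it suffices to show that $w$ is primitive in $L^*$.

Take $\Gamma=p^{-1}\mathbb Z_p\oplus p\mathbb Z_p$, and suppose after a change of basis that $w_1\in pL^*$. Since $w_1$ is primitive in $L_\Gamma$, the second row of $c_1$ is $p$ times a primitive row. Then $c_2^*c_1=-b_1b_2\equiv0\pmod p$ forces the first row of $c_2$ to be integral. So $w$ lies in $L$, which proves the claim.

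**Step 4: the remaining frames.** Let $j=1$, and let $w$ lie in $L$ and be primitive in some $L_\Gamma$. Let $\Pi$ be the saturation of its span in $L$. The span contains $p\Pi$, so it has index $p^i$ in $\Pi$ with $i\le2$.

If $i=0$, then $c_1$ or $c_2$ has a primitive column, because $B^0/pB^0$ contains no totally isotropic plane. Exactly $p$ members of $\mathcal G_1$ contain that column, so $\Psi_p\le p$. In all cases $\Psi_p\le p^2+p$.

Fix a generator $z_*$ for each of the two possible ideals $z\mathcal O_p$. A basis of $(z/z_*)\,y(\Pi)$ defines a frame $\mathbf x^0\in\mathcal A$ over
$$(\pi^0,U^0)=\big(z_*^{-3}p^{-2i}\pi,\ (\bar z_*/z_*)U\big).$$
Here $\mathrm{ord}_pN\pi^0=m-3-4i$. In particular $\pi$ is integral and $m\ge3$.

The pair $(x_1,x_2)$ is primitive in the lattice $\mathbb Z_px_1+\mathbb Z_px_2+p^iz_*\Lambda(\mathbf x^0)$, which has volume $1$. Given $\Lambda(\mathbf x^0)$, there is one such lattice if $i=0$, and at most $p^2+p+1$ if $i=1$ or $2$. With multiplicities, we need $p\,\theta^0(\pi^0,U^0)$ lattices for $i=0$, and $O(p^4\theta^0(\pi^0,U^0))$ for $i=1,2$. Now (7) gives the stated bound. ∎

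## 5. Equidistribution

For $\Phi\in C_c(\mathcal F(\mathbb A))$ put $\widehat\Phi(g)=\sum_{w\in\mathcal F(\mathbb Q)}\Phi(g^{-1}w)$. The stabilizer of a null pair is unipotent, so its adelic quotient is compact of volume $1$. Hence
$$\widehat\Phi\in C_c([G]),\qquad\int_{[G]}\widehat\Phi=\int_{\mathcal F(\mathbb A)}\Phi\,dw.\tag{8}$$
The same holds for $SL_3$ acting on independent pairs of vectors. Recall that $[G]$ has volume $1$ and $[H]$ has volume $2$.

Let $\tilde\mu$ be the image in $[G]$ of the invariant probability measure on $[\tilde H]$, where $\tilde H$ is the simply connected cover of $H$. We use the following case of a theorem of Gorodnik and Oh.

**Theorem** ([GO, Theorem 1.7]). *Let $G$ be a simply connected semisimple $\mathbb Q$-group, $H$ a connected absolutely simple $\mathbb Q$-subgroup with finite centralizer, and $g_i\in G(\mathbb A)$. Then the translates $\tilde\mu g_i$ are tight. If they converge to $\mu$, there are a connected $\mathbb Q$-subgroup $M$ and elements $d_i\in G(\mathbb Q)$, $h_i\in H(\mathbb A)$ such that $d_iHd_i^{-1}\subset M$ for large $i$ and $d_ih_ig_i$ converges. If $M=G$, then $\mu$ is the Haar probability measure.*

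**Proposition 10.** *Let $\gamma_i\in G(\mathbb A)$. Suppose there are primes $p_i\to\infty$, split in $E$, at which $\gamma_iL=L_\Gamma$ for some $\Gamma\in\mathcal G_1$. Then for every $f\in C_c([G])$,*
$$\int_{[H]}f(h\gamma_i)\,dh\longrightarrow2\int_{[G]}f.$$

*Proof.* The centralizer of $H$ preserves the $s$-axis, whose stabilizer over $\bar{\mathbb Q}$ is $SL_3\rtimes\langle\iota\rangle$. So the centralizer is $S_3=\langle\rho,\iota\rangle$. In particular $H$ lies in no proper parabolic subgroup.

The probability measure on $[H]$ is an average of $H(\mathbb A)$-translates of $\tilde\mu$. It therefore suffices to show that $M=G$ whenever $g_i\in H(\mathbb A)\gamma_i$.

Suppose not, and put $M_i=d_i^{-1}Md_i\supset H$. By Dynkin's classification, the maximal connected non-parabolic subgroups of $G_2$ are $SL_3$, $SO_4$ and the principal $PGL_2$. The last has dimension three and fixes no trace-zero octonion, so it does not contain $H$. The first two have nontrivial centres.

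Thus the centralizer of $M_i$ is a nontrivial Galois-stable subgroup of $S_3$. Since $E$ is a field, $\iota^+$ and $\iota^-$ are Galois conjugate. So, along a subsequence, this subgroup contains a fixed $\sigma\in\{\rho,\iota\}$.

The elements $d_i\sigma d_i^{-1}$ lie in the finite centralizer of $M$, and $d_ih_ig_i$ converges. Therefore $\gamma_i^{-1}\sigma\gamma_i$ is integral outside a fixed finite set of primes. For large $i$, $\sigma$ preserves $L_\Gamma$ at $p_i$, after an unramified extension of scalars.

The involution $\iota^+$ also preserves $L_\Gamma$, and together with $\sigma$ it generates $S_3$. Hence the projector $(1+\rho+\rho^2)/3$ preserves $L_\Gamma$. The $s$-axis is then an orthogonal summand of the self-dual lattice $L_\Gamma$, so $L_\Gamma$ contains its vectors of unit norm.

Such a vector is $c\ell$ with $c\in GL_2(\mathbb Z_{p_i})$. This forces $\mathbb Z_{p_i}^2\subset\Gamma$, a contradiction. ∎

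## 6. Counting frames

For a function $\Phi$ on $\mathcal Z(\mathbb A)$, put
$$\mathcal N(\Phi)=\int_{[H]}\sum_{\mathbf x\in\mathcal Z(\mathbb Q)}\Phi(h^{-1}\mathbf x)\,dh.$$
Let $\phi\ge0$ be continuous and compactly supported on $\prod_{v\in S}\mathcal Z^\circ(\mathbb Q_v)$. Let $\phi_T$ be its dilate by the scaling $\lambda=T$ at the real place. Set $\Phi_T=\phi_T\otimes\prod_{p\notin S}1_{\mathcal M_p}$.

**Proposition 11.** *As $T\to\infty$, $\ T^{-6}\mathcal N(\Phi_T)\to2\int\Phi_1\,d\mathbf x$.*

*Proof.* Let $P$ be large. We write $o_P(1)$ for a quantity tending to $0$ as $P\to\infty$, uniformly in $T$. Call $z$ *good* if no prime power $p^i>P$ with $i\ge2$ and $p\notin S$ divides $Nz$. Define $\Phi_T^P$ by restricting $\Phi_T$ to good $z$ and replacing $1_{\mathcal M_p}$ by $\Psi_p$ for $p>P$. Lemmas 7 and 8 give $\int\Phi_1^P=\int\Phi_1+o_P(1)$.

**Step 1: sums over $z$.** The elements $z\in E^\times$ that occur satisfy $\prod_{p\notin S}|Nz|_p^{-2}\asymp T^4$. At most $O(T^2/N\mathfrak d)$ of them are divisible by a given ideal $\mathfrak d$ prime to $S$.

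Put $b_p(\mathfrak d)=1/p$ if $N\mathfrak d=p$, and $b_p(\mathfrak d)=\beta_p(\mathfrak d)$ if $N\mathfrak d\ge p^2$. Then
$$\beta_p(z)\le1+\sum_{\mathfrak d\ne(1)}b_p(\mathfrak d)1_{z\in\mathfrak d},\qquad\sum_{\mathfrak d\ne(1)}\frac{b_p(\mathfrak d)}{N\mathfrak d}\ll p^{-2}.$$
Expanding the product over $p$ gives $\sum_z\prod_p\beta_p(z)\ll T^2$. It also shows that the $z$ which are not good contribute $o_P(1)T^2$, and that the factors at large primes can be removed with arbitrarily small error.

**Step 2: the main term.** For good $z$, the function $\Phi_T^P(z,\cdot)$ is a sum of translates $\Phi_z(\gamma^{-1}\cdot)$, one for each choice of cells at the primes $p>P$. For fixed $P$, the functions $\Phi_z$ have a common compact support and are equicontinuous. The largest prime factor of $Nz$ tends to infinity with $T$.

So Proposition 10 and (8) apply uniformly to all these translates, and
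$$\mathcal N(\Phi_T^P)=2\sum_z\int\Phi_T^P(z,w)\,dw+o(T^6).$$
Insert the factor $\prod_v|Nz|_v^2=1$. Lattice point counting in $E$, with the tail bound of Step 1, replaces the sum by the integral over $\mathbb A_E$. By Proposition 4,
$$T^{-6}\mathcal N(\Phi_T^P)\to2\int\Phi_1^P\,d\mathbf x.$$

**Step 3: the upper bound.** For good $z$ we have $\Phi_T\le\Phi_T^P$. For the other $z$, use the cells of Lemma 8. Each product of cells contributes $O(1)$, because the transform in (8) is bounded. By Step 1,
$$\mathcal N(\Phi_T)\le\mathcal N(\Phi_T^P)+o_P(1)T^6.$$

**Step 4: the lower bound.** Unfold $\mathcal N$ as a sum over the orbits $(\pi,\delta)$. By (8) for $SL_3$, only $O(1)$ rational pairs in the support of $\phi_T$ are primitive in prescribed lattices of volume $1$ at all $p\notin S$. The orbital integrals at $S$ are bounded. So Lemmas 7 and 9 give
$$\mathcal N(\Phi_T^P)\le\mathcal N(\Phi_T)+C\sum_{(\pi,\delta)}\prod_{p\mid d}O_{\pi,\delta}(\theta_p).\tag{9}$$
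In this sum, $d$ is the product of the primes $p\notin S$ with $p^2\mid N\pi$, and $d>P$. The element $\pi$ is integral outside $S$ and stays in a compact subset of $E_p^\times$ for $p\in S$. Also $\pi/T^3$ stays in a compact subset of $E_\infty^\times$. The class $\delta$ has even valuations away from $S$ and $d$.

Let $\pi_0$ be a representative of the class of $\pi$ in the reduced family of §2.1. For the trivial class take $\pi_0=1$; this one extra term does not affect Proposition 5. Put $m_0=\mathrm{ord}_pN\pi_0\in\{0,1\}$ and $r=\prod_{p\mid d}p^{m-m_0}$. Then $r>P$ and $|N\pi_0|\ll T^6/r$.

Given $\pi_0$ and $r$, there are $O(\prod_{p\mid d}(m+1))$ choices of $\pi$. For each there are at most $|\mathrm{Sel}(\pi_0)|\prod_{p\mid d}8$ choices of $\delta$. So the sum in (9) is
$$\ll\sum_{r>P}\ \sum_{|N\pi_0|\ll T^6/r}|\mathrm{Sel}(\pi_0)|\;r\,\psi_{\pi_0}(r),$$
where $\psi_{\pi_0}$ is multiplicative with $\psi_{\pi_0}(p^k)=Cp^{m_0-2}\min(1,p^{C-ck})$.

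Consider the range $R<r\le2R$, and put $Z=\exp\sqrt{\log R}$. Treat the $Z$-smooth $r$ by Rankin's trick with exponent $1/\log Z$, and remove a prime $p>Z$ from the others. This gives
$$\sum_{R<r\le2R}\psi_{\pi_0}(r)\ll(\log R)^{O(1)}\Big(\frac1Z+\sum_{p\mid N\pi_0,\ p>Z}\frac1p\Big).$$
By Proposition 5(b) and (c), this range contributes $O(T^6(\log R)^{O(1)}Z^{-1/4})$. The sum over dyadic $R\ge P$ is $o_P(1)T^6$.

Letting $T\to\infty$ and then $P\to\infty$ proves the proposition. ∎

## 7. Proof of Theorem 3

### 7.1. Removing the frames

Let $\varphi\ge0$ be continuous and compactly supported on $\prod_{v\in S}\mathcal W(\mathbb Q_v)$. Let $\varphi_T$ be its dilate under $\pi\mapsto T^3\pi$ at the real place, multiplied by $\prod_{p\notin S}1_{\mathcal W_p}$. We claim that the adelic orbital integrals satisfy
$$T^{-6}\sum_{(\pi,\delta),\ \delta\ne1}O_{\pi,\delta}(\varphi_T)\longrightarrow2\int\varphi_1.\tag{10}$$
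For large $T$, the elements $\pi$ that occur lie in a reduced family, so their rational stabilizers are trivial.

By a partition of unity, we may assume that $\varphi$ has small support. Trivialize the spaces $\mathcal L_U$ over this support, compatibly with their volume forms, and extend by dilation.

Choose a continuous compactly supported function $\psi\geq0$ of integral $1$ on the adelic space of independent pairs in three-space. Outside $S$, take it to be the indicator function of primitive pairs. Take its support at $S$ small enough that $Nz\ne0$ on it. Let $\psi_R$ be $R^{-6}$ times its dilate by $R$ at the real place, and put $\Theta_R=\widehat{\psi_R}\in C_c([SL_3])$. These functions have two properties.

- As $R\to\infty$, $\Theta_R\to1$ uniformly on compact sets. This is the usual count of primitive pairs with congruence conditions in a dilated region.
- The functions $\Theta_R$ are uniformly bounded when $R^3=q$ is prime. Indeed, a primitive pair in a lattice $\Lambda$ is primitive in one of the $q^2+q+1$ sublattices of index $q$. Each of these is $R$ times a unimodular lattice, so by (8) it has $O(1)$ primitive pairs in the support.

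Each point $h^{-1}(\pi,U)$ in the integrals (10) determines a unimodular lattice with level structure at $S$. Let $\mu_T$ be the resulting measure on the space of such lattices, with total mass the left side of (10).

By (3), a lattice vector of length at most $\epsilon$ gives a representative $t$ with $\|t\|\ll\epsilon^2T^2$. By Proposition 5, $\mu_T$ has bounded mass and gives mass $O(\epsilon^3)+o(1)$ to the lattices having such a vector. By Mahler's criterion, no mass escapes to infinity.

For the trivial class, $I=K_\pi$, and $\mathcal L_U$ contains the vector $1+u$. This vector is integral outside $S$ and bounded at $S$, so the normalized lattice has a vector of length $O(1/T)$. For large $T$, such lattices lie outside the support of $\Theta_R$.

Proposition 11, applied to $\varphi\otimes\psi_R$, now gives $\int\Theta_R\,d\mu_T\to2\int\varphi_1$ for each fixed $R$. Letting $R\to\infty$ and using the two properties proves (10).

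### 7.2. The mass formula

By additivity, we may assume that $\chi$ takes a constant value $\chi_v$ on each $\Sigma_v$. If $\prod\chi_v=-1$, there are no global classes, by Hilbert reciprocity. The formula in Theorem 3 is then zero as well.

If $\prod\chi_v=1$, choose $I$ of determinant $1$ that is anisotropic exactly where $\chi_v=-1$. By the Hasse–Minkowski theorem, every class to be counted is an orbit in $\mathcal W(\mathbb Q)$.

For $v\in S$, let $f_v\ge0$ be continuous and compactly supported on the open set of $\pi\in E_v^\times$ with $K_\pi\cong K_v$. The action of $H(\mathbb Q_v)$ on $\mathcal W(\mathbb Q_v)$ is proper, so there is a function $\varphi_v$ with
$$O_{\pi,\delta}(\varphi_v)=f_v(\pi)\,1_{\delta\in\Sigma_v}.$$
For $p\notin S$, let $f_p$ be the indicator function of $\{\pi\in\mathcal O_p:\mathrm{ord}_pN\pi\le1\}$. Let $f_T$ be $\prod_vf_v$, dilated by $T^3$ at infinity.

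Combine (10) with (2) and Lemma 7(a). The factors $\mathrm{vol}\,H(\mathbb Z_p)$ cancel, and we obtain
$$\sum_{\pi}f_T(\pi)\,\#\{1\ne\delta\in\mathrm{Sel}(\pi):\delta\in\Sigma_v\text{ for all }v\in S\}\ \sim\ 2\prod_{v\in S}\frac{|\Sigma_v|}{2^{r_v-1}}\int_{\mathbb A_E}f_T.$$
The squarefree sieve gives $\sum_\pi f_T(\pi)\sim\int f_T$. So the weighted mean is $2\prod_v|\Sigma_v|/2^{r_v-1}$, which is the value claimed.

Finally, consider the fields with the given completions and discriminant in a dyadic interval. By §2.1, they are parametrized with constant multiplicity by finitely many sets of $\pi$ of the type just considered. For these sets, $f_\infty$ is the indicator function of a relatively compact region of $E_\infty^\times$ whose boundary has measure zero. Approximate it from above and below by continuous functions, and sum over the dyadic intervals. This proves Theorem 3. ∎
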